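\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}

\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[The]{Definition}
\newtheorem{Result}[The]{\textbf{Main Result}}
\theoremstyle{remark}
\newtheorem{Rem}[The]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ray}{\mathcal{R}}
\newcommand{\Act}{\mathcal{A}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ln}[1]{\|#1\|_{\mathrm{Lip}}}

\title[Generalized characteristics and convexity of Chebyshev sets]{Generalized characteristics\\ and the convexity of Chebyshev sets\\ in finite-dimensional normed spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eikonal equation of an arbitrary norm on $\R^n$ outside a Chebyshev set, that is, a set in which each point of the space has exactly one nearest point. First, we use the maximizers of sup-convolutions of the distance function to follow its characteristics for all times. Then, replacing maxima by minimax values, we show that the normals to the set propagate along generalized characteristics of nonconvex Lipschitz Hamiltonians. Finally, we deduce that all Chebyshev sets of a finite-dimensional normed space are convex if and only if every exposed point of the unit ball is smooth. This criterion was known in dimension at most four. It answers, in every finite dimension, a question going back to Efimov, Stechkin and Klee.
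\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subset\R^n$ be a compact convex set with the origin in its interior, let $\|\cdot\|$ be its gauge and let $h$ be its support function. If $K=-K$, then $\|\cdot\|$ is a norm with unit ball $K$; symmetry will not be needed. Given a nonempty closed set $M\subset\R^n$, the distance function
\begin{equation}\label{eq:u}
u(x)=\min_{p\in M}\|x-p\|
\end{equation}
is a viscosity solution of the Dirichlet problem
\begin{equation}\label{eq:eik}
\begin{cases}
h(Du)=1\quad\text{in }\Omega:=\R^n\setminus M,\\
u|_{\partial\Omega}=0.
\end{cases}
\end{equation}
One calls $M$ a \emph{Chebyshev set} if, for every $x\in\R^n$, the minimum in \eqref{eq:u} is attained at a single point. In this paper we determine the bodies $K$ for which all Chebyshev sets are convex. The problem goes back to Efimov and Stechkin \cite{ES} and to Klee \cite{Klee}. What is known about it can be grouped as follows.

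First, Chebyshev sets in Euclidean spaces are convex (Bunt \cite{Bunt}, Motzkin \cite{Motzkin}), and the same is true whenever all boundary points of $K$ are smooth (see \cite{Klee}). In the plane smoothness is also necessary. Berdyshev \cite{Berdyshev} and Br\o ndsted \cite{Brondsted} found that it is not necessary for $n\geqslant3$, and that for $n=3$ the right condition is
\begin{equation}\label{eq:E}\tag{E}
\text{every exposed point of $K$ is a smooth point of $K$.}
\end{equation}
Brown \cite{Brown} extended this characterization to $n=4$. Condition \eqref{eq:E} is necessary in every dimension. To our knowledge, neither its sufficiency nor any other characterization has been established for $n\geqslant5$; see the accounts in \cite{BV,AT1,AT2}.

Second, the problem for \emph{bounded} sets was solved by Tsar'kov \cite{Tsarkov}: all bounded Chebyshev sets are convex if and only if the extreme points of the dual ball are dense in the dual sphere. This condition does not exclude unbounded nonconvex Chebyshev sets.

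Third, nonconvex Chebyshev sets have recently been constructed in every infinite-dimensional real Hilbert space \cite{Hilbert}. So \eqref{eq:E} can serve as a general criterion only in finite dimension. We prove that there it does.

\begin{Result}\label{res:1}
For every $n\geqslant1$ the following statements are equivalent:
\begin{enumerate}
\item[(a)] every Chebyshev set in $(\R^n,\|\cdot\|)$ is convex;
\item[(b)] every Chebyshev set which is the union of two closed half-spaces is convex;
\item[(c)] every exposed point of $K$ is smooth.
\end{enumerate}
\end{Result}

The implication from (c) to (a) comes from a statement about a single Chebyshev set, valid for any $K$. A vector $\xi_0\neq0$ is a \emph{proximal normal} to $M$ at $p_0\in M$ if, for some $\lambda>0$, the point $p_0$ minimizes the \emph{Euclidean} distance from $p_0+\lambda\xi_0$ to $M$. It \emph{supports} $M$ at $p_0$ if $\langle\xi_0,q-p_0\rangle\leqslant0$ for all $q\in M$.

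\begin{Result}\label{res:2}
Let $M$ be a Chebyshev set and let $\xi_0$ be a proximal normal to $M$ at $p_0$. Then every neighborhood of $(p_0,\xi_0)$ contains a pair $(p,\xi)$ such that $\xi$ exposes a point $\omega$ of $K$ and $p$ is the nearest point of $M$ to $p+t\omega$ for all $t\geqslant0$. If $\xi_0$ does not support $M$ at $p_0$, then the pair can be chosen so that $\omega$ is not smooth.
\end{Result}

In Section \ref{se:global} we follow the method applied to Dirichlet problems by Cannarsa, Cheng, Mazzola and Wang \cite{CCMW}, following Cannarsa and Cheng \cite{CC}. There, a solution given by an inf-convolution is tested with the sup-convolution for a short time, and the maximizers move along a generalized characteristic. When the solution increases along the way, the boundary is never reached and the step can be repeated indefinitely. A related use of monotone operators for metric projections in Hilbert spaces appears in \cite{FW}.

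Applied to \eqref{eq:eik}, with velocities restricted to a small cap of $K$, this method shows that each minimizing segment extends to a half-line. This fact is classical (Chebyshev sets in $\R^n$ are ``suns'' \cite{Klee,Vlasov}). It implies that a nonconvex Chebyshev set emits a half-line whose direction $\omega$ is a nonsmooth point of $K$. The difficulty is that $\omega$ need not be exposed.

Suppose that the faces of $K$ selected by all nearby normals to $M$ meet two disjoint caps $C_1$, $C_2$ of $K$. Then these normals satisfy a second Hamilton-Jacobi equation,
\begin{equation}\label{eq:second}
H(\xi):=h_{C_1}(\xi)-h_{C_2}(\xi)=0,
\end{equation}
where $h_C$ is the support function of $C$. The characteristics of \eqref{eq:second} are parallel to the face, so that propagating a point of $M$ along them produces a second nearest point. However, $H$ is neither convex nor smooth, and \eqref{eq:second} holds only near one covector. We therefore replace the extrema in the Lax-Oleinik formula by a minimax value, and the extremal points by the covectors at which this value reacts to changes of the Hamiltonian. We call such covectors \emph{active}. They propagate (Theorem \ref{thm:propagation}), and Baire's theorem reduces the general case to the situation just described.

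The minimax value is an elementary case of the generating function constructions of Chaperon \cite{Chaperon} and Viterbo \cite{Viterbo1}, and the notion of active covector is modeled on Viterbo's $\gamma$-support \cite{Viterbo2}. Theorem \ref{thm:propagation} is a relative of the involutivity theorem of Kashiwara and Schapira \cite{KS} and of the rigidity results in \cite{HLS,GV}. None of these results is used in the proofs.

Section \ref{se:prelim} collects preliminary material. In Section \ref{se:global} we construct the global characteristics of \eqref{eq:eik} and the associated set of normals. Section \ref{se:minimax} is devoted to the minimax operator and to the propagation theorem. The two main results are proved in Section \ref{se:convexity}. Two technical lemmas are proved in the appendices.

\medskip
\noindent{\bf Notations}. The symbols $|\cdot|$, $\langle\cdot,\cdot\rangle$, $B(x,r)$ and $\overline B(x,r)$ stand for the Euclidean norm, scalar product, open ball and closed ball. Nearest points refer to $\|\cdot\|$ unless we say otherwise. For a nonempty compact convex set $C$ we put $h_C(\xi)=\max_{w\in C}\langle\xi,w\rangle$, so that $h=h_K$. For a bounded Lipschitz function $\psi$ on $\R^n$ we put $\Ln{\psi}=\sup|\psi|+\mathrm{Lip}(\psi)$, where $\mathrm{Lip}(\psi)$ is the least Euclidean Lipschitz constant. The bounded Lipschitz functions of class $C^1$ form a Banach space $X$ for this norm. To mollify at scale $\tau$ means to convolve with a smooth probability density supported in $B(0,\tau)$.

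\section{Distance function from a Chebyshev set}\label{se:prelim}

\subsection{Exposed points and smooth points}
For $\xi\neq0$ and $\omega\in\partial K$, set
\[
F(\xi)=\{w\in K:\langle\xi,w\rangle=h(\xi)\},\qquad
N(\omega)=\{\eta\in\R^n: h(\eta)=\langle\eta,\omega\rangle=1\}.
\]
These sets are nonempty, compact and convex, and both maps have closed graph. The face $F(\xi)$ is contained in $\partial K$.

\begin{defn}[Exposed point, smooth point]
Let $\omega\in\partial K$. A vector $\xi\neq0$ \emph{exposes} $\omega$ if $F(\xi)=\{\omega\}$, and $\omega$ is \emph{exposed} if such a vector exists. The point $\omega$ is \emph{smooth} if $N(\omega)$ is a singleton.
\end{defn}

The set $N(\omega)$ is the subdifferential of $\|\cdot\|$ at $\omega$. Hence $\omega$ is smooth exactly when $\|\cdot\|$ is differentiable at $\omega$. Similarly, the subdifferential of $h_C$ at $\xi$ is the set of maximizers of $\langle\xi,\cdot\rangle$ on $C$.

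\subsection{Generalized gradients}
For a locally Lipschitz function $f$ on $\R^n$, Clarke's generalized gradient $\partial f(x)$ is the convex hull of all limits of sequences $Df(x_j)$, where $x_j\to x$ and $f$ is differentiable at $x_j$.

\begin{Pro}[{\cite[Chapter 2]{Clarke}}]\label{pro:clarke}
Let $f$ and $g$ be locally Lipschitz.
\begin{enumerate}
\item[(a)] The set $\partial f(x)$ is nonempty, compact and convex. For each $\delta>0$ we have $\partial f(y)\subset\partial f(x)+\overline B(0,\delta)$ for all $y$ near $x$.
\item[(b)] We have $\partial(f-g)(x)\subset\partial f(x)-\partial g(x)$ and $\partial(f^2)(x)\subset2f(x)\partial f(x)$. If $f$ is of class $C^1$ and $s\in\R$, then $\partial(f+sg)(x)=Df(x)+s\,\partial g(x)$.
\item[(c)] If $f$ is convex, then $\partial f$ is its subdifferential.
\item[(d)] For all $x,y$ there are $x'$ on the segment joining them and $\eta\in\partial f(x')$ such that $f(y)-f(x)=\langle\eta,y-x\rangle$.
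\end{enumerate}
\end{Pro}

\subsection{Minimizing directions}
Until the end of Section \ref{se:minimax} we work under the standing hypothesis
\begin{enumerate}
\item[({\bf SH})] $M$ is a Chebyshev set and $\Omega=\R^n\setminus M$ is not empty.
\end{enumerate}
Let $P(x)$ be the nearest point of $M$ to $x$, and put
\[
\nu(x)=\frac{x-P(x)}{u(x)}\in\partial K,\qquad x\in\Omega.
\]
The triangle inequality gives
\begin{equation}\label{eq:dom}
u(y)-u(x)\leqslant\|y-x\|,\qquad x,y\in\R^n.
\end{equation}

\begin{Lem}\label{lem:nu}
The map $\nu$ is continuous, and for each $x\in\Omega$ we have:
\begin{enumerate}
\item[(a)] $u(P(x)+t\nu(x))=t$ for $0\leqslant t\leqslant u(x)$;
\item[(b)] $\partial u(x)\subset N(\nu(x))$;
\item[(c)] $u(x+\varepsilon\nu(x))=u(x)+\varepsilon+o(\varepsilon)$ as $\varepsilon\to0^+$.
\end{enumerate}
\end{Lem}

\begin{proof}
If $x_j\to x$, then $\{P(x_j)\}$ is bounded and each of its cluster points is a nearest point to $x$. By uniqueness $P$ is continuous, and so is $\nu$.

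In (a), the inequality $\leqslant$ follows from \eqref{eq:u}, and the opposite one from \eqref{eq:dom} applied to the points $P(x)+t\nu(x)$ and $x$.

If $u$ is differentiable at $y\in\Omega$, then $h(Du(y))\leqslant1$ by \eqref{eq:dom} and $\langle Du(y),\nu(y)\rangle=1$ by (a). Thus $Du(y)\in N(\nu(y))$. Since $\nu$ is continuous and $N$ has closed graph and convex values, (b) follows.

Finally, (c) is a consequence of (b) and of Proposition \ref{pro:clarke} (a), (d).
\end{proof}

\section{Global characteristics}\label{se:global}

\subsection{Maximizers of the sup-convolution}
Let $C\subset K$ be nonempty, compact and convex. The positive type Lax-Oleinik operator of the Hamiltonian $h_C$ is
\[
T^{C}_tu(x)=\max_{w\in C}u(x+tw),\qquad t\geqslant0.
\]
By \eqref{eq:dom}, $T^C_tu(x)\leqslant u(x)+t$.

\begin{Lem}[Local step]\label{lem:local}
Let $x\in\Omega$ and suppose that $\nu(y)\in C$ for all $y$ in a neighborhood $V\subset\Omega$ of $x$. Then $T^C_tu(x)=u(x)+t$ for all sufficiently small $t>0$.
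\end{Lem}

\begin{proof}
Let $t>0$ be such that $x+sC\subset V$ for all $s\in[0,t]$. Fix $\lambda\in(0,1)$ and let $(s,w)$ maximize $u(x+sw)-\lambda s$ on $[0,t]\times C$. Put $y=x+sw$. Since $C$ is convex and contains $\nu(y)$, we have
\[
y+\varepsilon\nu(y)\in x+(s+\varepsilon)C,\qquad\varepsilon>0.
\]
If $s<t$, then by Lemma \ref{lem:nu} (c) this competitor increases the maximum by $(1-\lambda)\varepsilon+o(\varepsilon)$, which is absurd. Hence $s=t$. Comparison with $s=0$ gives $T^C_tu(x)\geqslant u(x)+\lambda t$, and we let $\lambda\to1$.
\end{proof}

We next concatenate local steps, as in \cite[Section 4]{CCMW}. The outcome is the classical result recalled in the introduction. Define the closed set
\[
\Ray=\{(p,\omega)\in M\times\partial K:\ u(p+t\omega)=t\ \text{ for all }t\geqslant0\}.
\]

\begin{Pro}[Global characteristics]\label{pro:rays}
We have $(P(x),\nu(x))\in\Ray$ for every $x\in\Omega$.
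\end{Pro}

\begin{proof}
Write $p=P(x)$ and $\omega=\nu(x)$. Fix $T,\delta>0$ and let $C=K\cap\overline B(\omega,\delta)$. Let $t$ be the largest number in $[0,T]$ such that $T^C_tu(x)=u(x)+t$, and let $y=x+tw$, with $w\in C$, be a corresponding maximizer. Then $u(y)>0$, so $y\in\Omega$, and
\[
\|y-p\|=\|u(x)\omega+tw\|\leqslant u(x)+t=u(y).
\]
Therefore $P(y)=p$ and
\[
|\nu(y)-\omega|=\frac{t\,|w-\omega|}{u(x)+t}<\delta.
\]
By continuity, $\nu$ takes its values in $C$ near $y$. Lemma \ref{lem:local} and the inclusion $y+sC\subset x+(t+s)C$ give $T^C_{t+s}u(x)=u(x)+t+s$ for small $s>0$. Hence $t=T$.

Letting $\delta\to0$, we obtain $u(x+T\omega)=u(x)+T$. Since $T$ is arbitrary, this and Lemma \ref{lem:nu} (a) prove the statement.
\end{proof}

\subsection{The set of normals}

\begin{defn}[Set of normals]
We denote by $\Lambda$ the union of $M\times\{0\}$ and of the set of pairs $(p,\xi)$, with $\xi\ne0$, such that $(p,\omega)\in\Ray$ for some $\omega\in F(\xi)$.
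\end{defn}

The set $\Lambda\subset M\times\R^n$ is closed, because $\Ray$ is closed and $\partial K$ is compact.

\begin{Lem}\label{lem:smooth}
Let $\xi\neq0$, $\omega\in F(\xi)$ and $(p,\omega)\in\Ray$. If $\omega$ is smooth, then $\xi$ supports $M$ at $p$.
\end{Lem}

\begin{proof}
For $q\in M$ and $t>0$ we have $\|p+t\omega-q\|\geqslant u(p+t\omega)=t$, that is,
\[
\|\omega+t^{-1}(p-q)\|\geqslant\|\omega\|.
\]
The gauge is differentiable at $\omega$, with gradient $\xi/h(\xi)$. Letting $t\to\infty$ we get $\langle\xi,p-q\rangle\geqslant0$.
\end{proof}

We shall reach $\Lambda$ through graphs of gradients of smooth functions. The following lemma is proved in Appendix \ref{app:A}.

\begin{Lem}[Smooth penalization]\label{lem:gk}
There are nonnegative functions $g_k\in C^\infty(\R^n)$, $k\geqslant1$, such that:
\begin{enumerate}
\item[(a)] $|g_k(y)-\frac k2u(y)^2|\leqslant\frac1k$ for $|y|\leqslant k$;
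\item[(b)] if $k_j\to\infty$, $y_j\to p$ and $Dg_{k_j}(y_j)\to\xi$, then $(p,\xi)\in\Lambda$.
\end{enumerate}
\end{Lem}

\section{Propagation of normals}\label{se:minimax}

Throughout this section a point $z\in\R^n$ is fixed.

\subsection{A minimax Lax-Oleinik operator}
For a nonnegative $g\in C^\infty(\R^n)$ and a bounded continuous $\psi:\R^n\to\R$, let
\[
S_{g,\psi}(y,\xi)=g(y)+\langle\xi,z-y\rangle-\tfrac12|\xi|^2-\psi(\xi).
\]
When $\psi$ is smooth, the critical points of $S_{g,\psi}$ are the solutions of
\begin{equation}\label{eq:crit}
\xi=Dg(y),\qquad y=z-\xi-D\psi(\xi).
\end{equation}
They correspond to the characteristics of the Hamiltonian $\frac12|\xi|^2+\psi(\xi)$ which leave the graph of $Dg$ and reach $z$ at time one. Let $\Gamma$ be the set of continuous maps $\gamma:\R^n\to\R^n\times\R^n$ such that $\gamma(a)=(z,a)$ outside some compact set, and define
\[
c_g(\psi)=\inf_{\gamma\in\Gamma}\ \max_{a\in\R^n}S_{g,\psi}(\gamma(a)).
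\]
The next lemma, proved in Appendix \ref{app:B}, shows in particular that $c_g(0)$ is the usual inf-convolution of $g$, evaluated at $z$.

\begin{Lem}\label{lem:cg}
The number $c_g(\psi)$ is finite and has the following properties.
\begin{enumerate}
\item[(a)] $|c_g(\psi_1)-c_g(\psi_0)|\leqslant\sup|\psi_1-\psi_0|$.
\item[(b)] $c_g(\psi)\geqslant\min_{y\in\R^n}\{g(y)+\frac12|z-y|^2-\psi(z-y)\}$, with equality if $\psi=0$.
\item[(c)] Let $\psi_0,\psi_1$ be bounded and of class $C^\infty$, let $E=\supp(\psi_1-\psi_0)$ be compact, and put $\psi_s=(1-s)\psi_0+s\psi_1$. If none of the functions $S_{g,\psi_s}$, $s\in[0,1]$, has a critical point in $\R^n\times E$, then $c_g(\psi_1)=c_g(\psi_0)$.
\end{enumerate}
\end{Lem}

With the functions $g_k$ of Lemma \ref{lem:gk}, we set
\[
c(\psi)=\limsup_{k\to\infty}c_{g_k}(\psi).
\]

\begin{Lem}\label{lem:c}
The functional $c$ is finite and $1$-Lipschitz for the uniform norm. Moreover,
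\begin{equation}\label{eq:lower}
c(\psi)\geqslant\min_{p\in M}\Big\{\tfrac12|z-p|^2-\psi(z-p)\Big\},
\end{equation}
with equality if $\psi=0$.
\end{Lem}

\begin{proof}
Let $\Phi(y)=\frac12|z-y|^2-\psi(z-y)$, and let $m_k=\min(g_k+\Phi)$ be attained at $y_k$. Since $g_k\to0$ on $M$, we have $\limsup m_k\leqslant\min_M\Phi$. As $g_k\geqslant0$ and $\Phi$ is coercive, the sequences $\{y_k\}$ and $\{g_k(y_k)\}$ are bounded. By Lemma \ref{lem:gk} (a), every cluster point of $\{y_k\}$ lies in $M$. Hence $\liminf m_k\geqslant\min_M\Phi$. All the assertions now follow from Lemma \ref{lem:cg} (a), (b).
\end{proof}

\subsection{Active pairs}

\begin{defn}[Active pair]\label{def:active}
Let $\psi$ be a bounded Lipschitz function and let $\xi\in\R^n$. The pair $(\psi,\xi)$ is \emph{inactive} if there is $\varepsilon>0$ such that
\[
c(\psi+\alpha+\beta)=c(\psi+\alpha)
\]
for all $\alpha,\beta\in X$ satisfying
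\begin{equation}\label{eq:small}
\Ln{\alpha}<\varepsilon,\qquad\Ln{\beta}<\varepsilon,\qquad\supp\beta\subset B(\xi,\varepsilon).
\end{equation}
Otherwise the pair is \emph{active}. We denote by $\Act$ the set of active pairs $(\psi,\xi)$ with $\psi\in X$.
\end{defn}

Active pairs take the place of the extremal points in a Lax-Oleinik formula. They satisfy the expected first order condition, even if $\psi$ is only Lipschitz.

\begin{Pro}\label{pro:location}
Let $\psi$ be bounded and Lipschitz. If $(\psi,\xi)$ is active, then $(z-\xi-w,\xi)\in\Lambda$ for some $w\in\partial\psi(\xi)$.
\end{Pro}

\begin{proof}
Suppose that the compact set $Z=\{(z-\xi-w,\xi):w\in\partial\psi(\xi)\}$ does not meet $\Lambda$. By Lemma \ref{lem:gk} (b), there are $\delta>0$ and $k_0$ such that, for $k\geqslant k_0$, the graph of $Dg_k$ stays at distance at least $\delta$ from $Z$. Choose $\varepsilon\in(0,\delta/8)$ such that
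\begin{equation}\label{eq:usc}
\partial\psi(\eta)\subset\partial\psi(\xi)+\overline B(0,\delta/4),\qquad\eta\in B(\xi,3\varepsilon).
\end{equation}

Let $\alpha,\beta\in X$ satisfy \eqref{eq:small}. For $s\in[0,1]$, let $\psi_s$ be the mollification of $\psi+\alpha+s\beta$ at a scale $\tau<\varepsilon$. Then $\supp(\psi_1-\psi_0)\subset B(\xi,2\varepsilon)$. The right-hand side of \eqref{eq:usc} is closed and convex, so for each $\eta\in B(\xi,2\varepsilon)$ there is $w\in\partial\psi(\xi)$ with
\[
|D\psi_s(\eta)-w|\leqslant\delta/4+2\varepsilon.
\]
Consequently, the point $(z-\eta-D\psi_s(\eta),\eta)$ is at distance at most $\delta/4+6\varepsilon<\delta$ from $Z$. For $k\geqslant k_0$ it does not belong to the graph of $Dg_k$. In view of \eqref{eq:crit}, $S_{g_k,\psi_s}$ has no critical point in $\R^n\times B(\xi,2\varepsilon)$, and Lemma \ref{lem:cg} (c) gives $c_{g_k}(\psi_1)=c_{g_k}(\psi_0)$.

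Letting $k\to\infty$ and then $\tau\to0$, we find $c(\psi+\alpha+\beta)=c(\psi+\alpha)$. Thus $(\psi,\xi)$ is inactive.
\end{proof}

In particular, the continuous map $\pi:X\times\R^n\to\R^n$ defined by $\pi(\psi,\xi)=z-\xi-D\psi(\xi)$ satisfies
\begin{equation}\label{eq:pi}
(\pi(\psi,\xi),\xi)\in\Lambda,\qquad(\psi,\xi)\in\Act.
\end{equation}

\begin{Pro}\label{pro:existence}
If $p_0$ is the only point of $M$ at minimal Euclidean distance from $z$, then $(0,z-p_0)\in\Act$.
\end{Pro}

\begin{proof}
Put $\xi_0=z-p_0$. Given $\varepsilon>0$, take $\beta\in X$ supported in $B(\xi_0,\varepsilon)$, with $\Ln{\beta}<\varepsilon$, $\beta\leqslant0$ and $\beta(\xi_0)<0$. Then
\[
\tfrac12|z-p|^2-\beta(z-p)>\tfrac12|z-p_0|^2\qquad\text{for every }p\in M.
\]
Since the minimum in \eqref{eq:lower} is attained, Lemma \ref{lem:c} gives $c(\beta)>c(0)$.
\end{proof}

\begin{Lem}[Locality]\label{lem:locality}
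The set $\Act$ is closed in $X\times\R^n$. Moreover, let $\psi,\theta\in X$, with $\theta$ compactly supported, and suppose that
\[
(\psi+s\theta,\xi)\notin\Act\qquad\text{for all }s\in[0,1]\text{ and }\xi\in\supp\theta.
\]
Then $c(\psi+\theta)=c(\psi)$.
\end{Lem}

\begin{proof}
Let $(\psi,\xi)\in X\times\R^n$ be inactive, with constant $\varepsilon$. Every $(\psi',\xi')\in X\times\R^n$ such that $\Ln{\psi'-\psi}<\varepsilon/2$ and $|\xi'-\xi|<\varepsilon/2$ is then inactive, with constant $\varepsilon/2$. So $\Act$ is closed.

For the second assertion it is enough to check that $s\mapsto c(\psi+s\theta)$ is constant near any given $s_0\in[0,1]$. Cover $\supp\theta$ by finitely many balls $B(\xi_i,\varepsilon_i)$, $1\leqslant i\leqslant m$, such that $(\psi+s_0\theta,\xi_i)$ is inactive with constant $\varepsilon_i$. By a partition of unity, write $\theta=\sum_i\theta_i$ with $\theta_i\in X$ and $\supp\theta_i\subset B(\xi_i,\varepsilon_i)$. Suppose that $|\sigma|\sum_i\Ln{\theta_i}<\min_i\varepsilon_i$. We apply Definition \ref{def:active} for $i=1,\dots,m$ in turn, with
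\[
\alpha=\sigma\sum_{l<i}\theta_l,\qquad\beta=\sigma\theta_i,
\]
and obtain $c(\psi+(s_0+\sigma)\theta)=c(\psi+s_0\theta)$.
\end{proof}

\subsection{Generalized characteristics of a Lipschitz Hamiltonian}
For a Lipschitz function $H=H(\xi)$, the generalized characteristic system reads $\dot p\in\partial H(\xi)$, $\dot\xi=0$. The following theorem gives propagation for its integrated form. No convexity of $H$ is required.

\begin{The}\label{thm:propagation}
Let $(\psi_*,\xi_*)\in\Act$ and $p_*=\pi(\psi_*,\xi_*)$. Let $H:\R^n\to\R$ be Lipschitz, and suppose that for some $r>0$
\begin{equation}\label{eq:vanish}
(\psi,\xi)\in\Act,\quad\Ln{\psi-\psi_*}<r,\quad|\xi-\xi_*|<r\quad\Longrightarrow\quad H(\xi)=0.
\end{equation}
Then, for every sufficiently small $s>0$, there is $w\in\partial H(\xi_*)$ such that
\[
(p_*+sw,\xi_*)\in\Lambda.
\]
In particular, $p_*+sw\in M$.
\end{The}

\begin{proof}
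Fix $\zeta\in C_c^\infty(B(\xi_*,r))$ equal to $1$ near $\xi_*$. Let $s>0$ be so small that the function $\theta=-s\zeta H$ satisfies $\Ln{\theta}<r/2$.

\medskip
\noindent{\bf Step 1}: We claim that
\begin{equation}\label{eq:invariance}
c(\psi+\theta)=c(\psi)\qquad\text{for all }\psi\in X\text{ with }\Ln{\psi-\psi_*}<r/2.
\end{equation}
For $\kappa>0$, let $\theta_\kappa=\operatorname{sign}(\theta)\max\{|\theta|-\kappa,0\}$. Then $\Ln{\theta_\kappa}\leqslant\Ln{\theta}$. The support of $\theta_\kappa$ lies in $\{|\theta|\geqslant\kappa\}$, which is a compact subset of the open set
\[
O=B(\xi_*,r)\cap\{H\neq0\}.
\]
Mollifying $\theta_\kappa$ at a small scale, we obtain $\tilde\theta\in X$ with
\[
\supp\tilde\theta\subset O,\qquad\Ln{\tilde\theta}<r/2,\qquad\sup|\tilde\theta-\theta|\leqslant2\kappa.
\]
By \eqref{eq:vanish}, no pair $(\psi+\sigma\tilde\theta,\xi)$ with $\sigma\in[0,1]$ and $\xi\in O$ is active. Hence $c(\psi+\tilde\theta)=c(\psi)$ by Lemma \ref{lem:locality}, and $|c(\psi+\theta)-c(\psi)|\leqslant2\kappa$ by Lemma \ref{lem:c}. Since $\kappa$ is arbitrary, \eqref{eq:invariance} holds.

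\medskip
\noindent{\bf Step 2}: We show that $(\psi_*+\theta,\xi_*)$ is active. Let $0<\varepsilon<r/4$. Since $(\psi_*,\xi_*)$ is active, there are $\alpha,\beta\in X$ which satisfy \eqref{eq:small} with $\xi=\xi_*$ and for which $c(\psi_*+\alpha+\beta)\neq c(\psi_*+\alpha)$. Applying \eqref{eq:invariance} to both sides, we get
\[
c(\psi_*+\theta+\alpha+\beta)\neq c(\psi_*+\theta+\alpha),
\]
as required.

\medskip
\noindent{\bf Step 3}: Near $\xi_*$ we have $\theta=-sH$, and therefore
\[
\partial(\psi_*+\theta)(\xi_*)=D\psi_*(\xi_*)-s\,\partial H(\xi_*).
\]
By Proposition \ref{pro:location}, there is $w\in\partial H(\xi_*)$ such that
\[
(p_*+sw,\xi_*)=\big(z-\xi_*-D\psi_*(\xi_*)+sw,\ \xi_*\big)\in\Lambda.\qedhere
\]
\end{proof}

\section{Convexity of Chebyshev sets}\label{se:convexity}

\subsection{Characteristics with exposed directions}
The next theorem is Main Result \ref{res:2}.

\begin{The}\label{thm:exposed}
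Let $M$ be a Chebyshev set, let $\xi_0$ be a proximal normal to $M$ at $p_0$, and let $U$ be an open neighborhood of $(p_0,\xi_0)$. Then there are $(p,\xi)\in U$, with $\xi\neq0$, and $\omega\in\partial K$ such that
\[
F(\xi)=\{\omega\},\qquad(p,\omega)\in\Ray.
\]
If $\xi_0$ does not support $M$ at $p_0$, they can be chosen so that $\omega$ is not smooth.
\end{The}

\begin{proof}
The existence of a proximal normal implies $M\neq\R^n$, so ({\bf SH}) holds. The statement is not affected if $\xi_0$ is multiplied by a positive number. Taking this number small, we may assume that $p_0$ is the only point of $M$ at minimal Euclidean distance from $z:=p_0+\xi_0$. We use the results of Section \ref{se:minimax} with this $z$.

We shrink $U$ so that $\xi\neq0$ on $U$. If $\xi_0$ does not support $M$ at $p_0$, we fix $q\in M$ with $\langle\xi_0,q-p_0\rangle>0$ and shrink $U$ further so that $\langle\xi,q-p\rangle>0$ on $U$. The last assertion will then follow from the first one and Lemma \ref{lem:smooth}.

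\medskip
\noindent{\bf Step 1}: Choice of an active pair. The set
\[
W=\{(\psi,\xi)\in\Act:\ (\pi(\psi,\xi),\xi)\in U\}
\]
contains $(0,\xi_0)$ by Proposition \ref{pro:existence}. It is open in $\Act$, which is a complete metric space by Lemma \ref{lem:locality}. Thus $W$ is a nonempty Baire space.

Let $\mathscr Q$ be the countable family of closed Euclidean balls with rational center and radius. For $Q\in\mathscr Q$, the set
\[
W_Q=\{(\psi,\xi)\in W:\ F(\xi)\cap Q\neq\varnothing\}
\]
is closed in $W$, so its boundary in $W$ is closed and nowhere dense. Choose $(\psi_*,\xi_*)\in W$ outside all these boundaries (this is the argument of Fort \cite{Fort}). Then, for every $Q\in\mathscr Q$,
\begin{equation}\label{eq:generic}
F(\xi_*)\cap Q\neq\varnothing\quad\Longrightarrow\quad W_Q\text{ is a neighborhood of }(\psi_*,\xi_*)\text{ in }\Act.
\end{equation}
Put $p_*=\pi(\psi_*,\xi_*)$ and $F_*=F(\xi_*)$. We have $(p_*,\xi_*)\in U$, and by \eqref{eq:pi} there is $\omega\in F_*$ with $(p_*,\omega)\in\Ray$. It remains to prove that $F_*=\{\omega\}$. Assume the contrary.

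\medskip
\noindent{\bf Step 2}: A second Hamilton-Jacobi equation. Since $F_*$ is convex and is not a point, its relative interior contains some $\omega'\neq\omega$. Let $L$ be the affine hull of $F_*$, and fix $\delta>0$ such that
\begin{equation}\label{eq:delta}
|\omega-\omega'|>2\delta,\qquad L\cap\overline B(\omega',2\delta)\subset F_*.
\end{equation}
Take $Q_1,Q_2\in\mathscr Q$, of diameter at most $\delta$, with $\omega\in Q_1$ and $\omega'\in Q_2$. Define
\[
C_i=K\cap Q_i\quad(i=1,2),\qquad H=h_{C_1}-h_{C_2}.
\]
If $F(\xi)$ meets $Q_i$, then $h_{C_i}(\xi)=h(\xi)$. Hence $H(\xi)=0$ for all $(\psi,\xi)\in W_{Q_1}\cap W_{Q_2}$. By \eqref{eq:generic}, condition \eqref{eq:vanish} holds for some $r>0$. Moreover, the equality $h_{C_i}(\xi_*)=h(\xi_*)$ gives $\partial h_{C_i}(\xi_*)=F_*\cap Q_i$, so that
\[
\partial H(\xi_*)\subset(F_*\cap Q_1)-(F_*\cap Q_2).
\]

\medskip
\noindent{\bf Step 3}: A second nearest point. By Theorem \ref{thm:propagation}, there are $s>0$ and $\omega_i\in F_*\cap Q_i$ such that
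\[
p':=p_*+s(\omega_1-\omega_2)\in M.
\]
The first condition in \eqref{eq:delta} implies $\omega_1\neq\omega_2$, and so $p'\neq p_*$. The point $\omega-\omega_1+\omega_2$ belongs to $L$ and is at distance at most $2\delta$ from $\omega'$. By the second condition, it belongs to $F_*\subset\partial K$. Therefore $x=p_*+s\omega$ satisfies
\[
\|x-p'\|=s\,\|\omega-\omega_1+\omega_2\|=s=\|x-p_*\|.
\]
Since $(p_*,\omega)\in\Ray$, we also have $u(x)=s$. Thus $p_*$ and $p'$ are distinct nearest points to $x$, which contradicts the Chebyshev property.
\end{proof}

\subsection{The characterization}
We can now prove Main Result \ref{res:1}.

\begin{The}\label{thm:main}
Let $K\subset\R^n$ be a compact convex set with the origin in its interior. If $K$ satisfies \eqref{eq:E}, then every Chebyshev set is convex. Otherwise, there is a nonconvex Chebyshev set which is the union of two closed half-spaces.
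\end{The}

\begin{proof}
Let $M$ be a nonconvex Chebyshev set. Choose a point $z_0\notin M$ in the convex hull of $M$, and let $p_0\in M$ minimize the Euclidean distance from $z_0$. Then $\xi_0=z_0-p_0$ is a proximal normal to $M$ at $p_0$. The affine function $\langle\xi_0,\cdot-p_0\rangle$ is positive at $z_0$, hence at some point of $M$. So $\xi_0$ does not support $M$ at $p_0$, and Theorem \ref{thm:exposed} yields an exposed point of $K$ which is not smooth. This proves the first assertion.

The second one is classical (see \cite{Brondsted,AT2}), and we include its short proof. Let $\omega$ be exposed and not smooth. Take $\xi_1\in N(\omega)$ exposing $\omega$, take $\eta\in N(\omega)\setminus\{\xi_1\}$, and set $\xi_2=(\xi_1+\eta)/2\in N(\omega)$. Then $F(\xi_2)\subset F(\xi_1)$, so $\xi_2$ exposes $\omega$ as well. The vectors $\xi_1,\xi_2$ are distinct and $\langle\xi_i,\omega\rangle=1$, so they are linearly independent. It follows that the set
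\[
M=M_1\cup M_2,\qquad M_i=\{p:\langle\xi_i,p\rangle\leqslant0\},
\]
is not convex. For $x\notin M$ and $p\in M_i$ we have
\[
\|x-p\|\geqslant\langle\xi_i,x-p\rangle\geqslant\langle\xi_i,x\rangle>0,
\]
and the first two inequalities are both equalities if and only if $p=x-\langle\xi_i,x\rangle\,\omega$. Hence $x-\big(\min_i\langle\xi_i,x\rangle\big)\omega$ is the only nearest point of $M$ to $x$.
\end{proof}

\begin{Rem}
Condition \eqref{eq:E} can be read on the dual ball $K^\circ=\{h\leqslant1\}$. A point $\xi\in\partial K^\circ$ is smooth if and only if $F(\xi)$ is a singleton $\{\omega\}$, and such a point is exposed if and only if $N(\omega)=\{\xi\}$. Thus all Chebyshev sets are convex exactly when every smooth point of the dual ball is exposed.
\end{Rem}

\appendix

\section{Smoothing the squared distance}\label{app:A}

\begin{proof}[Proof of Lemma \ref{lem:gk}]
Let $G_k=\frac k2u^2$. By Proposition \ref{pro:clarke} (b) and Lemma \ref{lem:nu} (b), we have $\partial G_k(x)=\{0\}$ for $x\in M$, and $\partial G_k(x)\subset k\,u(x)N(\nu(x))$ for $x\in\Omega$. Together with Proposition \ref{pro:rays}, this shows that
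\begin{equation}\label{eq:Gk}
(P(x),\eta)\in\Lambda\quad\text{and}\quad\|x-P(x)\|=\frac{h(\eta)}k\qquad\text{whenever }\eta\in\partial G_k(x).
\end{equation}

Fix $k$. By Proposition \ref{pro:clarke} (a) and compactness, $\overline B(0,k)$ is covered by finitely many balls $B(x_i,r_i)$, with $r_i<1/k$, such that
\[
\partial G_k(y)\subset\partial G_k(x_i)+\overline B(0,1/k),\qquad y\in B(x_i,2r_i).
\]
Let $g_k$ be the mollification of $G_k$ at a scale which is less than $\min_ir_i$ and small enough for (a) to hold. Clearly $g_k\geqslant0$. If $y\in B(x_i,r_i)$, then $Dg_k(y)$ is an average of values of $DG_k$ on $B(x_i,2r_i)$, so it lies in the closed convex set $\partial G_k(x_i)+\overline B(0,1/k)$. Therefore, for each $y\in\overline B(0,k)$, there are $x$ and $\eta\in\partial G_k(x)$ with
\[
|y-x|\leqslant1/k,\qquad|Dg_k(y)-\eta|\leqslant1/k.
\]

In the situation of (b), this provides points $x'_j\to p$ and vectors $\eta_j\in\partial G_{k_j}(x'_j)$ with $\eta_j\to\xi$. By \eqref{eq:Gk}, we have $P(x'_j)\to p$ and $(P(x'_j),\eta_j)\in\Lambda$. Since $\Lambda$ is closed, $(p,\xi)\in\Lambda$.
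\end{proof}

\section{Properties of the minimax value}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:cg}]
The maximum in the definition of $c_g(\psi)$ exists, because $S_{g,\psi}(z,a)\to-\infty$ as $|a|\to\infty$. Completing the square, we have
\begin{equation}\label{eq:square}
S_{g,\psi}(y,\xi)=g(y)+\tfrac12|z-y|^2-\tfrac12|\xi+y-z|^2-\psi(\xi).
\end{equation}
Let $\gamma=(y(\cdot),\xi(\cdot))\in\Gamma$. The map $a\mapsto\xi(a)+y(a)-z$ is continuous and equals the identity outside a compact set. By Brouwer's theorem it has a zero. Evaluating \eqref{eq:square} there, we obtain the inequality in (b). In particular $c_g(\psi)$ is finite, and (a) follows from the definition.

Next, let $\psi=0$ and let $y_0$ minimize $g+\frac12|z-\cdot|^2$. Take a continuous map $y(\cdot)$, with values in the segment from $y_0$ to $z$, which equals $y_0$ for $|a|\leqslant R$ and $z$ for $|a|\geqslant R+1$. Then $\gamma(a)=(y(a),a+z-y(a))$ belongs to $\Gamma$, and
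\[
S_{g,0}(\gamma(a))=g(y(a))+\tfrac12|z-y(a)|^2-\tfrac12|a|^2.
\]
If $R$ is large, this never exceeds $g(y_0)+\frac12|z-y_0|^2$. The proof of (b) is complete.

For (c) we use Moser's path method. Write $S_s=S_{g,\psi_s}$ and let $\nabla$ be the gradient in $(y,\xi)$. Define
\[
V_s(y,\xi)=\big(\psi_1(\xi)-\psi_0(\xi)\big)\frac{\nabla S_s(y,\xi)}{|\nabla S_s(y,\xi)|^2}
\]
where $\nabla S_s\neq0$, and $V_s(y,\xi)=0$ where $\xi\notin E$. By assumption these two open sets cover $[0,1]\times\R^n\times\R^n$, and the two definitions agree on their intersection. Thus $V$ is smooth.

The derivative of $S_s$ with respect to $\xi$ is $z-y-\xi-D\psi_s(\xi)$. Its length tends to infinity with $|y|$, uniformly for $\xi\in E$ and $s\in[0,1]$. Hence $|\nabla S_s|$ has a positive lower bound on $[0,1]\times\R^n\times E$, and $V$ is bounded. It therefore generates diffeomorphisms $\Theta_s$ of $\R^n\times\R^n$, $s\in[0,1]$, with $\Theta_0$ the identity. Since
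\[
\frac{\partial S_s}{\partial s}+\langle\nabla S_s,V_s\rangle=0,
\]
we have $S_1\circ\Theta_1=S_0$. Finally, $\Theta_1$ fixes every point $(y,\xi)$ with $\xi\notin E$, so $\gamma\mapsto\Theta_1\circ\gamma$ is a bijection of $\Gamma$. We conclude that $c_g(\psi_1)=c_g(\psi_0)$.
\end{proof}

\end{document}
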